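# Stability, Selection and Pulsation of Zeldovich–Frank-Kamenetskii Flames at Arbitrary Lewis Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the stability of planar flames in the thermo-diffusive model of combustion at large but finite Zeldovich number $\beta=1/\epsilon$, for Lewis numbers $\ell$ in an arbitrary compact subset of $(0,\infty)$. In one space dimension there is exactly one threshold, $\ell_*=1+4(1+\sqrt3)\epsilon+o(\epsilon)$. Below it the flame is nonlinearly stable and is selected by an open set of steep initial data. Above it the flame is nonlinearly unstable, and at $\ell_*$ a branch of pulsating flames bifurcates. We also locate the window of multidimensional spectral stability. The main obstacle is that for $\ell\ne1$ the reactive-diffusive zone has an eigenvalue problem of its own, with neither a small parameter nor a comparison principle. We prove that this problem is stable for every $\ell\le1$, and then match it to the convective-diffusive zone by means of an Evans function in which the spatial exponents are independent variables.

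## 1 Introduction

The thermo-diffusive system
$$\theta_t=\Delta\theta+Yf(\theta),\qquad Y_t=\ell^{-1}\Delta Y-Yf(\theta)\tag{1}$$
is the basic model of a premixed flame. Here $\theta$ is the reduced temperature, $Y$ is the fuel concentration, $\ell$ is the Lewis number, and $f$ is an Arrhenius rate with Zeldovich number $\beta=1/\epsilon$. Zeldovich and Frank-Kamenetskii (ZFK) computed the speed of its planar flames by what is now called *high activation energy asymptotics (HAEA)* [23]. Berestycki, Nicolaenko and Scheurer justified their formula [2]. Jelbart, Kristiansen and Szmolyan gave a geometric construction for $\ell=1$ [12], and left two problems open: non-unity Lewis number, and stability and selection. Jelbart has since extended the existence theory to $\ell\neq1$ [11].

The formal stability theory goes back to Sivashinsky [21]; see also [4, 13, 16]. The closest rigorous results concern the *near-equidiffusional* regime $\ell=1+O(\epsilon)$. There, Terman [22] justified the predicted instabilities, and Glangetas and Roquejoffre [7] proved the exchange of stability between planar and cellular flames. Outside this regime there are numerical Evans function computations [8], results for discontinuous or singular kinetics [3, 14], and nonlinear theorems which assume spectral stability [6]. To our knowledge, stability has not been proved at high activation energy for any fixed $\ell\ne1$.

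The difficulty lies inside the reactive-diffusive zone, which may support modes with growth rates of order $\epsilon^{-2}$. Such *fast-time instabilities* do occur in related flame problems [17], and they have been investigated for $\ell\neq1$ by formal and numerical methods [15]. If $\ell\to1$, the problem governing them becomes scalar and self-adjoint. For fixed $\ell\ne1$ it is a non-self-adjoint problem of fourth order.

In this work we prove that there is no fast-time instability for any $\ell\le1$ (Proposition 3.3). We also derive a dispersion relation which is valid at all slower rates, uniformly in $\ell$ (Proposition 5.1). Together these give the full one-dimensional stability diagram (Theorem 4.1) and the multidimensional spectral window (Theorem 4.2). The values of the thresholds are those predicted by HAEA, and our spectral conclusions overlap with [7, 22] when $\ell=1+O(\epsilon)$.

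The paper is organised as follows. Section 2 introduces the model and the formal theory. In Section 3 we construct the flame and analyse the two zones. The main results are stated in Section 4 and proved in Section 5. Section 6 contains a summary and outlook.

## 2 The ZFK system and HAEA

We consider (1) with
$$f(\theta)=\frac{1}{2\ell\epsilon^2}\,\chi(\theta)\,e^{\psi(\theta)/\epsilon},$$
where $\chi,\psi\in C^\infty(\mathbb R)$ are fixed and satisfy
$$\chi(0)=0,\quad\chi(1)=1,\quad\chi\ge0\text{ on }[0,1],\qquad\psi(1)=0,\quad\psi'(1)=1,\quad\psi<0\text{ on }[0,1).$$
The choice $\chi=\theta$, $\psi=\theta-1$ gives the system of [11], up to scaling. It reduces to the ZFK equation of [12] when $\ell=1$ and $Y=1-\theta$. The full Arrhenius law with a smooth ignition cutoff is also included.

Throughout, we fix $L\ge2$, take $\ell\in[1/L,L]$, and put $\kappa=1/(4L)$. Limits as $\epsilon\to0$ are uniform in $\ell$. The constants $C,\rho>0$ may change from line to line. Until Section 5.3 they depend only on $L,\chi,\psi$.

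### 2.1 Formal stability analysis via HAEA

Define the reduced Lewis number
$$m=\epsilon^{-1}(1-\ell^{-1}).$$
For bounded $m$, HAEA predicts that a mode with growth rate $\lambda$ and transverse wave number $k$ satisfies [13, 21]
$$4\Gamma^2(\Gamma-1)=m\big((\Gamma-1)^2-4k^2\big),\qquad\Gamma=\sqrt{1+4\lambda+4k^2}.\tag{2}$$
The following facts are classical. Set $m_0=4(1+\sqrt3)$ and $\tau_0=\frac14\sqrt{3+2\sqrt3}$.

**Lemma 2.1.** *Consider the roots of (2) with $\operatorname{Re}\lambda\ge0$ and $(\lambda,k)\ne(0,0)$.*

*(a) For $k=0$ there are none if $m<m_0$. At $m=m_0$ there is a simple pair $\pm i\tau_0$, with $d\operatorname{Re}\lambda/dm>0$. For $m>m_0$ there are two, both with $\operatorname{Re}\lambda>0$.*

*(b) For $k>0$ there are none if $-2<m<32/3$. If $m>32/3$ and $k^2=1/24$, there is one with $\operatorname{Re}\lambda>0$.*

*Proof.* For $k=0$ the equation is $4\Gamma^2=m(\Gamma-1)$. If $m\le0$, its roots are real and less than $1$. If $m\ge16$, they are real and greater than $1$. In between, $\operatorname{Re}\lambda=(m^2-8m-32)/128$ and $|\Gamma|^2=m/4$. This gives (a).

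Fix $k>0$. For $m=0$ there is no root with $\operatorname{Re}\lambda\geq0$, and such roots stay bounded for bounded $m$. Their number can therefore change only at the imaginary axis. A root $\lambda=0$ requires $m=-2\Gamma^2<-2$. For a nonzero imaginary root, put $x=\operatorname{Re}\Gamma>1$. The real and imaginary parts of (2) give
$$1+4k^2=\tfrac23(x^2-x+1),\qquad m=\frac{4(2x-1)^2}{3(x-1)}\ge\frac{32}3.$$
For $k^2=1/24$ this forces $x=3/2$ and $m=32/3$. Since there is an unstable root $\Gamma\sim m/4$ for large $m$, (b) follows. ∎

## 3 Singular perturbation analysis

### 3.1 The travelling wave

Let $z=x+ct$. In the reactive-diffusive zone we use
$$\theta=1-\epsilon u,\qquad Y=\epsilon\ell y,\qquad z=\epsilon\xi,\qquad\gamma=\epsilon c.$$
Put $P_\epsilon(u)=\frac12\chi(1-\epsilon u)e^{\psi(1-\epsilon u)/\epsilon}$. This function and its first two derivatives are $O(e^{-\rho u})$ on $[0,1/\epsilon]$, and $P_\epsilon\to\frac12e^{-u}$ in $C^\infty_{\rm loc}$. After one integration, the travelling wave equations read
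$$u'=\gamma u-j,\qquad y'=\ell\gamma y-j,\qquad j'=-P_\epsilon(u)y.\tag{3}$$
For $\epsilon=0$, the positive branch of the stable manifold of the origin is $y=u$, $j=U$, where
$$u'=-U,\quad U=\sqrt{1-(1+u)e^{-u}},\quad U'=-\omega,\quad\omega=\tfrac12ue^{-u}.\tag{4}$$
We normalise all profiles by $u(0)=1$, and write
$$\varphi=P_\epsilon(u),\qquad g=-P_\epsilon'(u)y,\qquad\xi_\epsilon=-1/(20\epsilon).$$

**Lemma 3.1.** *For small $\epsilon$, system (1) has a travelling wave $\Theta_*=(\theta_*,Y_*)$ from $(0,1)$ at $-\infty$ to $(1,0)$ at $+\infty$, with values in $(0,1)^2$. It depends smoothly on $\ell$, and $c\to1$, $\partial_\ell c\to0$. It approaches its limits like $O(e^{3\kappa z/2})$ and $O(e^{-\rho z/\epsilon})$ respectively, as do its derivatives. Moreover,*
$$|g|+|\varphi-\tfrac12\mathbf 1_{\xi>0}|\le Ce^{-\rho|\xi|}\quad(\xi\ge\xi_\epsilon),\qquad|g|+|\varphi|\le Ce^{-\rho/\epsilon}\quad(\xi\le\xi_\epsilon),\tag{5}$$
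*and $\partial_\ell g$, $\partial_\ell\varphi$ obey the same bounds. As $\epsilon\to0$, $(\varphi,g)$ converges locally uniformly to $(\frac12e^{-u},\omega)$, evaluated along (4).*

*Proof.* Let $c\in[\frac12,2]$. Follow the positive branch of the one-dimensional stable manifold of (3) up to $u=1$, where $j=\sqrt{1-2/e}+o(1)>\frac12$. For $1\le u\le u_1:=1/(8\epsilon)$, use
$$\frac{dy}{du}=\frac{j-\ell\gamma y}{j-\gamma u},\qquad\frac{dj}{du}=\frac{P_\epsilon(u)y}{j-\gamma u}.$$
Here $y$ stays positive and $j$ increases. The denominators exceed $\frac14$, and $dy/du\le2$. Dominated convergence gives $j(u_1)\to1$. Gronwall's inequality for the variational equations gives $\partial_{c,\ell}\,j=O(\epsilon)$ and $\partial_{c,\ell}\,y=O(\epsilon u^2)$.

Temporarily place the point $u=u_1$ at $z=0$, and let $Y_1$ be the value of $Y$ there. On $z\le0$ we solve
$$J=\int_{-\infty}^zYf(\theta),\qquad\theta=\tfrac78e^{cz}+\int_z^0e^{c(z-s)}J\,ds,\qquad1-Y=(1-Y_1)e^{\ell cz}+\ell\int_z^0e^{\ell c(z-s)}J\,ds.$$
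We have $f(0)=0$, and $f,f',f''$ are $O(e^{-\rho/\epsilon})$ near $[0,7/8]$. Hence this is a contraction for $(\theta,1-Y)$ in the supremum norm with weight $e^{-3\kappa z/2}$, and $J(0)$ is exponentially small in $C^1(c,\ell)$.

The two pieces form a wave exactly when $c-j(u_1)=J(0)$. This equation has a unique solution $c$, with the stated properties. On $z\le0$, $\theta$ is a strongly decaying solution of $\theta''-c\theta'+O(e^{-\rho/\epsilon})\theta=0$. Therefore $\theta'/\theta=c+o(1)$, and $\theta$ is positive and increasing. The maximum principle gives $0<Y<1$. Finally, $-2\le u'\le-\frac14$ for $1\le u\le u_1$, so $1/(80\epsilon)\le u(\xi_\epsilon)<u_1$. The bounds (5) and their $\ell$-derivatives follow. ∎

We call $\Theta_*$ the *ZFK flame*. For $\chi=\theta$ and $\psi=\theta-1$ it is the strong heteroclinic connection of [11, 12].

### 3.2 Equations in the convective-diffusive zone

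Let $\mathcal L_k$ be the linearisation of (1) about $\Theta_*$, in the moving frame, for transverse wave number $k\ge0$. We use the spaces
$$X_\kappa=\{V:e^{-\kappa z}V\in C_0(\mathbb R)\},\qquad\|V\|_\kappa=\|e^{-\kappa z}V\|_\infty,\qquad X=X_\kappa\cap C_0(\mathbb R).$$
Spectra are taken in $X_\kappa$. The operator $\mathcal L_k$ is sectorial. Its limits at $\pm\infty$ are triangular, and their symbols show that the essential spectrum lies in $\operatorname{Re}\lambda\le-\kappa/2$. In $\Omega=\{\operatorname{Re}\lambda>-\kappa/4\}$ the spectrum therefore consists of isolated eigenvalues of finite multiplicity [9, 18]. Also $\mathcal L_0\Theta_*'=0$.

Write the perturbation as $(\epsilon a,-\epsilon\ell b)$. The eigenvalue problem becomes
$$(\partial_\xi-n_1-\gamma)(\partial_\xi+n_1)a=(\partial_\xi-n_2-\ell\gamma)(\partial_\xi+n_2)b=\varphi b-ga,\tag{6}$$
where $n_i=\epsilon\nu_i$, and $\nu_1,\nu_2$ are the roots with the larger real part of
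$$\nu_1^2+c\nu_1=\lambda+k^2,\qquad\nu_2^2+\ell c\nu_2=\ell\lambda+k^2.$$
In $\Omega$ we have $\operatorname{Re}\nu_i>-\kappa$. If $\operatorname{Re}\lambda\ge0$ and $(\lambda,k)\ne(0,0)$, then $\operatorname{Re}\nu_i>0$, and eigenfunctions decay exponentially at both ends. In the convective-diffusive zone the right-hand side of (6) is exponentially small, so the admissible modes are close to $a=e^{(n_1+\gamma)\xi}$ and $b=e^{(n_2+\ell\gamma)\xi}$. Subtracting the two quadratic equations gives
$$(\nu_1-\nu_2)(c+\nu_1+\nu_2)=-\epsilon m(\nu_2^2-k^2).\tag{7}$$

### 3.3 Equations in the reactive-diffusive zone

In this subsection $u,U,\omega$ are given by (4), $\varphi=\frac12e^{-u}$, and integrals are over $\xi\in\mathbb R$ unless indicated. Put $k=0$, fix $\Lambda=\epsilon^2\lambda$, and let $\epsilon\to0$ in (6). This gives the *fast-time problem*
$$\Lambda a-a''=w,\qquad\ell\Lambda b-b''=w,\qquad w=\omega a-\varphi b.\tag{8}$$
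Note that $U''=(\varphi-\omega)U$. Define
$$h=\omega/U,\qquad\Pi=1-e^{-u}=U^2+2\omega,\qquad\varpi=-\Pi'=2\varphi U.$$
Both $\omega$ and $\varpi$ are probability densities on $\mathbb R$.

**Lemma 3.2.** *We have*

*(a) $U\le\Pi\le\sqrt2\,U$ and $\Pi\le U+\omega$;*

*(b) $\sqrt2\,h\le e^{-2u/3}$;*

*(c) $2h+\omega'/\omega\ge1/\sqrt2$.*

*Proof.* Part (a) follows from the nonnegativity of
$$\Pi^2-U^2=e^{-u}(u-1+e^{-u}),\qquad2U^2-\Pi^2=2e^{-u}(\sinh u-u),$$
$$U^2-(U^2+\omega)^2=e^{-u}-(1+u/2)^2e^{-2u}.$$
Jensen's inequality gives $U^2=\int_0^ure^{-r}dr\ge\frac12u^2e^{-2u/3}$, which is (b). The left-hand side of (c) equals $(u-1+e^{-u})/(uU)$, and
$$e^{2u}\big[2(u-1+e^{-u})^2-u^2U^2\big]=\sum_{n\ge1}(n-1)\big[2^{n-2}(n-8)+n^2-n+4\big]\frac{u^n}{n!}.$$
The coefficients vanish for $n\le5$ and are positive for $n\ge6$. ∎

**Proposition 3.3 (Fast-time stability).** *Let $0<\ell\le1$, $\operatorname{Re}\Lambda\ge0$ and $\Lambda\ne0$. Then (8) has no nonzero bounded solution.*

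*Proof.* The limiting systems at $\pm\infty$ are hyperbolic, so bounded solutions decay exponentially. Put $q=b/U$. If $\ell=1$, then $a=b$ and $\Lambda\int|b|^2+\int U^2|q'|^2=0$, so $b=0$.

Assume $\ell<1$, and put
$$\alpha=1-\ell,\qquad\delta=\sqrt\ell,\qquad s=\sqrt\Lambda,\qquad v=(b-a)/\alpha.$$
Then $|\arg s|\le\pi/4$ and
$$\Lambda v-v''=\Lambda b,\qquad q''-2hq'=\ell\Lambda q+\alpha hv.\tag{9}$$
At $+\infty$, $U$ is asymptotic to a multiple of $e^{-\xi/\sqrt2}$, whereas $\operatorname{Re}\sqrt{1/2+\ell\Lambda}>1/\sqrt2$ and $v$ decays exponentially. Hence $q$ and its derivatives also decay exponentially. This justifies all integrations by parts below. Set
$$A^2=\int\Pi|q'|^2,\qquad B^2=\int(1-e^{-2u/3})\omega|v|^2,\qquad D^2=\int|v'|^2.$$
Steps 1 and 2 show that the $\varpi$-means of $q$ and $v$ are negatively correlated. Steps 3 and 4 show that heat conduction forces the opposite sign.

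*Step 1: an energy inequality.* Multiplying the second equation in (9) by $U^2\bar q$ gives
$$\operatorname{Re}\int\omega b\bar v\le-\alpha^{-1}\int U^2|q'|^2.$$
The first equation gives $\operatorname{Re}\Lambda\int b\bar v\ge D^2$, and also
$$\operatorname{Re}\int b'\bar v'=D^2+\operatorname{Re}(\Lambda^{-1})\int|v''|^2\ge D^2.$$
Since $w=\ell\Lambda b-b''$, we get $\operatorname{Re}\int w\bar v\ge(1+\ell)D^2$. On the other hand, $w=\omega b-\varphi b-\alpha\omega v$. Therefore
$$\operatorname{Re}\int\varpi q\bar v+2(1+\ell)D^2+\frac2\alpha\int U^2|q'|^2+2\alpha\int\omega|v|^2\le0.\tag{10}$$

Next let $Q=q'$ and $R=Q'-hQ$. By (9), $\ell\Lambda Q=(R-hQ-\alpha hv)'$. Multiplying by $U\bar Q$ and using $(UQ)'=UR$, we obtain
$$\int U|R|^2+\frac12\int\Big(2h+\frac{\omega'}\omega\Big)\omega|Q|^2\le\alpha\operatorname{Re}\int\omega v\bar R\le\int U|R|^2+\frac{\alpha^2}4\int h\omega|v|^2.$$
By Lemma 3.2(b),(c), this gives $\int\omega|q'|^2\le\frac12\alpha^2\int e^{-2u/3}\omega|v|^2$. Inserting this in (10) yields
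$$\operatorname{Re}\int\varpi q\bar v+2(1+\ell)D^2+\frac2\alpha A^2+2\alpha B^2\le0.\tag{11}$$

*Step 2: reduction to the means.* Let $q_0=\int\varpi q=\int\Pi q'$ and $v_0=\int\varpi v$. Hoeffding's covariance identity reads
$$\int\varpi q\bar v-q_0\bar v_0=\iint K(\xi,\zeta)\,q'(\xi)\bar v'(\zeta),\qquad K=\min(\Pi(\xi),\Pi(\zeta))-\Pi(\xi)\Pi(\zeta).$$
By Lemma 3.2(a), $|d\xi|\le\sqrt2\,|d\Pi|/(\Pi(1-\Pi))$. Using the values of $\Pi$ as coordinates, and folding the square along its diagonal, we find
$$\iint\frac{K^2}{\Pi(\xi)}\le2\int_0^1\!\!\int_0^x\frac{(1-x)(x+r)}{x^2(1-r)}\,dr\,dx=2\int_0^1\Big(\frac{-\ln(1-x)-x}{x^2}+1+\ln(1-x)\Big)dx=2.$$
The covariance is thus at most $\sqrt2AD\le D^2+A^2/(2\alpha)$ in modulus. Hence (11) implies
$$\mathcal Q:=(1+2\ell)D^2+\frac3{2\alpha}A^2+2\alpha B^2\le-\operatorname{Re}(q_0\bar v_0).\tag{12}$$

*Step 3: an identity for the means.* Define
$$F_s(\xi)=\int_0^\infty e^{-sr}\omega(\xi+r)\,dr,\qquad G_s(\xi)=\int_0^\infty e^{-sr}\omega(\xi-r)\,dr,\qquad W=\frac{F_{\delta s}-F_s}{(1-\delta)s}.$$
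Then
$$F_s'=sF_s-\omega,\qquad G_s'=\omega-sG_s,\qquad W'=\delta sW-F_s.$$
In particular, $[(U+G_s)(U-F_s)]'=-sU(F_s+G_s)$. By (9), $v$ is the convolution of $b$ with $\frac s2e^{-s|\xi|}$. Consequently
$$2\int\omega v=s\int(F_s+G_s)Uq=\int(U+G_s)(U-F_s)q'=q_0+\int\big[G_s(U-F_s)-2\omega\big]q'-I,\tag{13}$$
where $I=\int F_sUq'$.

The kernel of $I$ is not uniformly localised as $s\to0$, so we evaluate $I$ using the equation. By (9), $Z=Uq'-\delta sb$ satisfies
$$Z'+\delta sZ=\omega(\alpha v+q'+\delta sq).$$
Integrating $(WZ)'$ and $(F_sb)'$ over $\mathbb R$ gives
$$I-\delta s\int F_sb=\int\omega W(\alpha v+q'+\delta sq),\qquad I+s\int F_sb=\int\omega(U+F_s)q.$$
Eliminating $\int F_sb$, we obtain
$$(1+\delta)I=\delta\int\varsigma q+\int\omega W(\alpha v+q'),\qquad\varsigma:=\omega(U+F_s+sW).\tag{14}$$

We claim that
$$|W|\le u,\qquad|\varsigma|\le2\omega U,\qquad|G_s(U-F_s)-2\omega|\le2\sqrt2\,\omega.\tag{15}$$
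The first bound follows from $|W|\le\int_0^\infty r\omega(\xi+r)\,dr=u$.

For the second, $F_s+sW$ is the integral of $\omega(\xi+r)$ against
$$\frac{e^{-\delta sr}-\delta e^{-sr}}{1-\delta}=\frac\delta{1-\delta}\int_\delta^1(1+xsr)e^{-xsr}\,\frac{dx}{x^2}.$$
This is an average of values $(1+\zeta)e^{-\zeta}$ with $|\arg\zeta|\le\pi/4$. These have modulus at most $1$, because $|1+\zeta|^2\le1+2\operatorname{Re}\zeta+2(\operatorname{Re}\zeta)^2\le e^{2\operatorname{Re}\zeta}$.

For the third, $U(1-U)-G_s(U-F_s)$ is the integral of $\omega(\xi-r)\omega(\xi+r')$ over $r,r'>0$ against $1-e^{-sr}+e^{-s(r+r')}$. This factor has modulus at most $\sqrt2(1-e^{-r\operatorname{Re}s})+e^{-r\operatorname{Re}s}\le\sqrt2$. Since $2\omega-U(1-U)=\Pi-U\ge0$, the third bound follows.

Now $2\omega U=-(U^2)'$ is a probability density. Hence $\varsigma_0=\int\varsigma$ satisfies $|\varsigma_0|\le1$, and
$$\Big|\int\varsigma q-\varsigma_0q_0\Big|\le\int\big[U^2(1-\Pi)+\Pi(1-U^2)\big]|q'|=\int(2\omega+2U^2e^{-u})|q'|\le\frac72\int\omega|q'|.$$
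In the last step we used $U^2\le u/e$. Moreover, $v_0-\int\omega v=\int(\Pi-U)v'$ and $0\le\Pi-U\le\omega$. Combining these facts with (13)–(15) gives
$$2v_0=\Big(1-\frac{\delta\varsigma_0}{1+\delta}\Big)q_0+\mathfrak e,\tag{16}$$
where, with $p=2\sqrt2(1+\delta)+\frac72\delta$,
$$|\mathfrak e|\le2\int\omega|v'|+\frac1{1+\delta}\int(p+u)\omega|q'|+(1-\delta)\int u\omega|v|.$$

*Step 4: closing the estimate.* Use $\omega\,|d\xi|=h\,|du|$, Lemma 3.2(b), and $\omega/\Pi=u/(2(e^u-1))\le\frac12e^{-u/2}$. These give
$$4\int\omega^2\le\sqrt2\int_0^\infty ue^{-5u/3}du=\frac{9\sqrt2}{25}<0.72^2,$$
$$\int\frac{(p+u)^2\omega^2}{\Pi}\le\frac3{7\sqrt2}\Big[\Big(p+\frac67\Big)^2+\frac{36}{49}\Big]\le4.34+14.14\delta+12.14\delta^2\le(2.1+3.5\delta)^2,$$
$$\int\frac{u^2\omega}{1-e^{-2u/3}}\le\frac1{\sqrt2}\int_0^\infty\frac{u^2\,du}{e^{2u/3}-1}=\frac{27}{4\sqrt2}\sum_{n\ge1}n^{-3}<2.4^2.$$
Therefore
$$|\mathfrak e|\le0.72D+\frac{2.1+3.5\delta}{1+\delta}A+2.4(1-\delta)B.$$
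By (16),
$$\operatorname{Re}(q_0\bar v_0)\ge\frac{|q_0|^2}{2(1+\delta)}-\frac{|\mathfrak e||q_0|}2\ge-\frac{1+\delta}8|\mathfrak e|^2.$$
Inserting this in (12) and applying the Cauchy–Schwarz inequality, we arrive at
$$\mathcal Q\le\Big[0.0648\,\frac{1+\delta}{1+2\delta^2}+(1-\delta)\Big(\frac{(2.1+3.5\delta)^2}{12}+0.36\Big)\Big]\mathcal Q.$$
The first term in the bracket is at most $0.0648\cdot\frac98<0.073$. The second is at most $0.7275+\delta/2-\delta^3<0.864$. Thus $\mathcal Q\le0.94\,\mathcal Q$, so $\mathcal Q=0$. Hence $v=0$, and then $b=0$ and $a=0$. ∎

## 4 The main result

We write solutions of (1) on the line in the moving frame, as $\Theta(z,t)=(\theta,Y)$.

**Theorem 4.1.** *There exist $\epsilon_0>0$ and a function*
$$\ell_*(\epsilon)=1+4(1+\sqrt3)\,\epsilon+o(\epsilon)$$
*such that the following hold for all $\epsilon\in(0,\epsilon_0)$ and $\ell\in[1/L,L]$.*

*(i) If $\ell<\ell_*$, the only spectrum of $\mathcal L_0$ in $\operatorname{Re}\lambda\ge0$ is the simple eigenvalue $0$. There are $r,\sigma,C>0$, depending on $\epsilon$ and $\ell$, such that every solution with $d:=\|\Theta(\cdot,0)-\Theta_*\|_X\le r$ is global, stays $Cd$-close to $\Theta_*$ in $X$, and satisfies*
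$$\|\Theta(\cdot,t)-\Theta_*(\cdot+p_\infty)\|_\kappa\le Cd\,e^{-\sigma t},\qquad\|\Theta(\cdot,t)-\Theta_*(\cdot+p_\infty)\|_\infty\to0$$
*for some $p_\infty\in\mathbb R$.*

*(ii) If $\ell>\ell_*$, then $\mathcal L_0$ has an eigenvalue with positive real part, and $\Theta_*$ is orbitally unstable in $X$.*

*(iii) At $\ell=\ell_*$ the nonzero spectrum in $\operatorname{Re}\lambda\ge0$ is a simple pair $\pm i\tau_*$, with $\tau_*=\tau_0+o(1)$, which crosses the axis transversally. A smooth branch of pulsating flames bifurcates from $(\Theta_*,\ell_*)$. These solutions are nonconstant and periodic in time in a uniformly moving frame, and their period tends to $2\pi/\tau_*$ at the bifurcation point.*

*In addition, for fixed $\ell\ne1$, the operator $\mathcal L_0$ has a real eigenvalue $\dfrac{2\ell\epsilon}{\ell-1}(1+o(1))$ as $\epsilon\to0$.*

The neighbourhood in (i) contains data which equal the fresh state $(0,1)$ on a half-line, as one sees by cutting off the tail of $\Theta_*$. The ZFK speed is therefore *selected* in the sense of [1]. This includes $\chi=\theta$, for which the fresh state is itself unstable. The small eigenvalue is the relaxation rate, or growth rate, of the "slowly varying flames" of HAEA [4].

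**Theorem 4.2.** *Let $\iota>0$ be small, and let $\epsilon$ be sufficiently small depending on $\iota$.*

*(i) If $-2+\iota\le m\le\frac{32}3-\iota$, then for every $k>0$ the operator $\mathcal L_k$ has no spectrum in $\operatorname{Re}\lambda\ge0$.*

*(ii) If $m\le-2-\iota$ or $m\ge\frac{32}3+\iota$, then some $\mathcal L_k$ has an eigenvalue with positive real part.*

## 5 Matching and proof

### 5.1 A uniform dispersion relation

**Proposition 5.1.** *There is an $\eta>0$ such that the following holds for small $\epsilon$. Consider the region where $\epsilon^2(|\lambda|+k^2)\le\eta$, and either $k=0$, $\lambda\in\Omega$, or $k>0$, $\operatorname{Re}\lambda\ge0$. In this region the eigenvalues of $\mathcal L_k$, counted with multiplicity, are the zeros of*
$$\mathcal D(\lambda,k)=2M\nu_2(c+2\nu_2)(c+\nu_1+\nu_2)-m(\nu_2^2-k^2).\tag{17}$$
*The function $M$ is analytic in $\lambda$, real for real $\lambda$, and satisfies $|M-1|\le\frac1{10}$. On bounded sets $M\to1$ uniformly as $\epsilon\to0$, and $\partial_\ell M=O(1)$ there when $k=0$.*

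*Proof.* We first set $\varphi=g=0$ for $\xi<\xi_\epsilon$. We treat $n_1,n_2$ in (6) as *independent* variables in a fixed polydisc, whose radius $r_0$ is small compared with $\rho$. The case $\epsilon=0$ is included, without truncation.

*Construction of an Evans function.* By (5), Volterra iteration produces solutions $J_1,J_2$ of (6) which are asymptotic at $-\infty$ to $(e^{(n_1+\gamma)\xi},0)$ and $(0,e^{(n_2+\ell\gamma)\xi})$ respectively.

At $+\infty$ the exponents are $n_1+\gamma$, $-n_1$, and two numbers near $\pm1/\sqrt2$. Let $\mathfrak b$ be the linear functional giving the coefficient of the mode with exponent near $1/\sqrt2$. On $\ker\mathfrak b$ the component $b$ decays at a rate bounded below independently of $\epsilon$ and $r_0$. Thus
$$\mathfrak a=\lim_{\xi\to\infty}e^{-(n_1+\gamma)\xi}(a'+n_1a)$$
exists there. The coefficients converge exponentially and uniformly by (5). All these objects are therefore analytic in $n=(n_1,n_2)$, have bounded $\ell$-derivatives, and converge as $\epsilon\to0$.

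For $\epsilon=0$ and $n=0$ we have $(a-b)''=0$, so $J_1+J_2=(U,U)$. The solution $J_1$ has $a=b+1$, and hence $(Ub'-U'b)'=-U\omega$. This Wronskian tends to $-\frac12$ at $+\infty$, so $\mathfrak b(J_1)\ne0$. After shrinking $r_0$, there is a unique $\varkappa$ such that
$$(a,b)=J_2+(1+\varkappa)J_1\in\ker\mathfrak b.$$
Define $E_\epsilon(n_1,n_2)=\mathfrak a(a,b)$.

*The diagonal.* If $n_1=n_2=n$, then $(\partial_\xi+n)$ annihilates
$$(\partial_\xi-n-\gamma)a-(\partial_\xi-n-\ell\gamma)b.$$
This expression decays faster than $e^{-n\xi}$ at $-\infty$, so it vanishes identically. It follows that
$$E_\epsilon(n,n)=(\gamma+2n)\,e_\epsilon(n),\qquad e_\epsilon(n)=\lim_{\xi\to\infty}e^{-(n+\gamma)\xi}a.$$
For $\epsilon=0$ we have $a-b=\varkappa e^{n\xi}$, so $e_0=\varkappa$. Denote the derivative in $n$ at $n=0$ by a dot. Then $(U\dot b'-U'\dot b)'=-\dot\varkappa U\omega$, and this Wronskian goes from $1$ at $-\infty$ to $0$ at $+\infty$. Hence $e_0'(0)=2$.

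*The transverse derivative.* Now let $\epsilon=0$ and $n_2=0$, and let the dot denote the derivative in $n_1$ at $0$. Then $\dot a-\dot b$ is affine with slope $1$, and $\dot b$ decays at $+\infty$. Hence $\partial_{n_1}E_0(0,0)=1$.

Taking difference quotients, we obtain
$$E_\epsilon=M_1(n_1-n_2)+(\gamma+2n_2)\big(e_\epsilon(0)+2M_2n_2\big).\tag{18}$$
The functions $M_1,M_2$ are analytic and have bounded $\ell$-derivatives on a smaller polydisc. As $\epsilon\to0$ they converge uniformly to functions which equal $1$ at the origin.

*Removing the truncation.* Return to $n_i=\epsilon\nu_i$. On $\xi\le\xi_\epsilon$, solve the Dirichlet problem for (6) in the weighted space by a Neumann series. The free solution operator is $O(\epsilon^{-2})$, and the coefficients are $O(e^{-\rho/\epsilon})$. Thus the admissible solutions are characterised at $\xi_\epsilon$ by
$$(a',b')^{\mathrm T}=\big[\operatorname{diag}(n_1+\gamma,\,n_2+\ell\gamma)+O(e^{-\rho/\epsilon})\big](a,b)^{\mathrm T}.$$
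Replace $J_1,J_2$ by the admissible solutions with the same values $(a,b)$ at $\xi_\epsilon$. Between $\xi_\epsilon$ and $0$ the discrepancy grows by a factor of at most $C\epsilon^{-1}e^{Cr_0/\epsilon}$, so it remains exponentially small.

The construction above now gives a function $\mathcal E$, with $\mathcal E-E_\epsilon$ and its $\ell$-derivative exponentially small. The admissible solutions at $+\infty$ are those with $\mathfrak a=\mathfrak b=0$. Hence $\mathcal E$ is a nonvanishing analytic multiple of the Evans function, and its zeros are the eigenvalues, with multiplicity [18].

Translation invariance gives $\mathcal E=0$ at $\lambda=k=0$. Consequently $e_\epsilon(0)$ is exponentially small, and so is
$$\mathcal R=\mathcal E-E_\epsilon+(\gamma+2n_2)e_\epsilon(0).$$
The function $\mathcal R$ is analytic in $(\lambda,k^2)$ in a fixed neighbourhood of the origin and vanishes at the origin. By Schwarz's lemma,
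$$|\mathcal R|\le Ce^{-\rho/\epsilon}\min(1,|\lambda|+k^2)\le Ce^{-\rho/\epsilon}|\nu_2|$$
in the region considered, and the same holds for $\partial_\ell\mathcal R$. Since $\operatorname{Re}(c+2\nu_2)\ge\frac12$, we may absorb $\mathcal R$ into $M_2$. This gives
$$\mathcal E=\epsilon M_1(\nu_1-\nu_2)+2\epsilon^2M_2\nu_2(c+2\nu_2).$$
By (7), $\mathcal E=\epsilon^2M_1\mathcal D/(c+\nu_1+\nu_2)$ with $M=M_2/M_1$. Choosing $\eta$ small completes the proof. ∎

**Lemma 5.2.** *Given $\eta>0$, there is an $\eta'>0$ such that the following holds for small $\epsilon$. Suppose that either $k=0$ and $\ell\le1+\eta'$, or $k\ge0$ and $|\ell-1|\le\eta'$. Then $\mathcal L_k$ has no eigenvalue with $\operatorname{Re}\lambda\ge0$ and $\epsilon^2(|\lambda|+k^2)\ge\eta$.*

*Proof.* Otherwise, take a sequence of eigenfunctions with $\epsilon,\eta'\to0$ and $\|a\|_\infty+\|b\|_\infty=1$. Put $\Lambda=\epsilon^2\lambda$ and $\hat k=\epsilon k$. The operators on the left of (6) have inverses on $L^\infty$ of norm at most $C/(|\Lambda|+\hat k^2)$. Since $\varphi$ and $g$ are bounded, so are $\Lambda$ and $\hat k$. Pass to a subsequence along which the parameters converge and $(a,b)$ converges locally uniformly.

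The limit is nonzero. If it were zero, (5) would give
$$\big(\ell\Lambda+\hat k^2+\ell\gamma\partial_\xi-\partial_\xi^2+\tfrac12\mathbf 1_{\xi>0}\big)b\to0$$
uniformly. This operator has a uniformly bounded inverse, because $-\partial_\xi^2+\frac12\mathbf 1_{\xi>0}$ has spectrum $[0,\infty)$. So $b$, and then $a$, would tend to zero uniformly, contrary to the normalisation.

In the first case the limit solves (8) with $\ell\le1$. In the second it solves (8) with $\ell=1$ and with $\Lambda+\hat k^2$ in place of $\Lambda$. Both contradict Proposition 3.3. ∎

### 5.2 Location of the spectrum

For $k=0$, we have $\mathcal D=\nu_2\Delta$, where
$$\Delta(\lambda)=2M(c+2\nu_2)(c+\nu_1+\nu_2)-m\nu_2.$$
Since $\Delta(0)>0$, the eigenvalue $0$ is always simple. We distinguish three ranges of $m$.

*The range $m\le0$, that is, $\ell\le1$.* By Lemma 5.2 and symmetry, it suffices to exclude zeros of $\Delta$ with $\lambda\ne0$ in the closed first quadrant. There $\arg\nu_2\in[0,\pi/2]$, while the numbers
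$$c+2\nu_1=\sqrt{c^2+4\lambda},\qquad c+2\nu_2=(1-\ell)c+\sqrt{\ell^2c^2+4\ell\lambda},$$
and hence their mean, have arguments in $[0,\pi/4]$. The number $2M(c+2\nu_2)(c+\nu_1+\nu_2)/\nu_2$ is therefore nonzero, with argument at most $\pi/2+\arcsin\frac1{10}$ in modulus. It cannot equal $m$.

*The range $m\ge m_1$.* If $m_1>m_0$ is a large enough constant, then $\Delta(1)<0<\Delta(0)$. There is an eigenvalue in $(0,1)$.

*The range $0\le m\le m_1$.* Here $\ell\to1$, so Lemma 5.2 applies. The first term of $\Delta$ grows like $|\lambda|$ and the second at most like $|\lambda|^{1/2}$. All eigenvalues with $\operatorname{Re}\lambda\ge0$ thus lie in a fixed bounded set. On bounded sets,
$$\Delta\to2\Gamma^2-\tfrac12m(\Gamma-1).$$
The $m$-derivatives converge as well, because $\partial_m=\epsilon\ell^2\partial_\ell$.

By Lemma 2.1(a) and the implicit function theorem, a simple pair of zeros near $\pm i\tau_0$ crosses the axis transversally at a unique $m_*=m_0+o(1)$. By Hurwitz's theorem there is no other crossing, there is no zero in $\operatorname{Re}\lambda\ge0$ for $m<m_*$, and there are two for $m>m_*$. Setting $\ell_*=(1-\epsilon m_*)^{-1}$ proves the spectral assertions in Theorem 4.1(i)–(iii).

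For fixed $\ell\neq1$, we have $\epsilon\Delta\to-(1-\ell^{-1})\nu_2$ near $\lambda=0$. By Hurwitz's theorem, $\Delta$ has exactly one zero near $0$, which is necessarily real. It satisfies $m\nu_2=2+o(1)$, and $\nu_2\sim\lambda$. This is the small eigenvalue in Theorem 4.1.

*Proof of Theorem 4.2.* Suppose that (i) fails along a sequence $\epsilon\to0$. By Lemma 5.2 the eigenvalues are zeros of (17). They have bounded $|\lambda|+k^2$, since the two terms in (17) grow with exponents $3/2$ and at most $1$. A limit $(\lambda,k)\ne(0,0)$ would solve (2), contradicting Lemma 2.1. If $(\lambda,k)\to(0,0)$, then (17) gives
$$2\lambda+(2+m)k^2=o(|\lambda|+k^2),$$
which is impossible for $\operatorname{Re}\lambda\ge0$ and $m\ge-2+\iota$.

For (ii), the case $m\ge11>m_0$ is covered by $k=0$. The case $\frac{32}3+\iota\le m\le11$ follows from Lemma 2.1(b) and Hurwitz's theorem. If $m\le-2-\iota$, then $\ell^{-1}=1+\epsilon|m|$, and
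$$\mathcal D(0,k)=k^2\big[2Mc\,\ell^{-1}(1+O(k^2))+m(1+O(k^2))\big]<0$$
for a small fixed $k>0$ and small $\epsilon$. At $\lambda=ck$ we have $\nu_2=k$, so $\mathcal D>0$. There is an eigenvalue in $(0,ck)$. ∎

### 5.3 Completing the proof of Theorem 4.1

From now on $\epsilon$ is fixed, and constants may depend on $\epsilon$ and $\ell$.

*Assertion (i).* We combine weighted and unweighted norms, as in [6, 20]. Write $\Theta=\Theta_*(\cdot+p(t))+V$, with $V$ in the spectral complement of $\Theta_*'$ in $X_\kappa$. This is possible near $\Theta_*$ by the implicit function theorem. Then
$$V_t+\dot p\,\Theta_*'(\cdot+p)=\mathcal L_0V+N,\qquad|N|\le C(|p|+\|V\|_\infty)|V|.$$
The operator $\mathcal L_0$ is sectorial and has a spectral gap on this complement. As long as $|p|+\|V\|_\infty$ stays below a small constant, projection and Gronwall's inequality give
$$\|V\|_\kappa+|\dot p|\le Cd\,e^{-\sigma t}.\tag{19}$$

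It remains to control $\|V\|_\infty$. Let $(\theta_p,Y_p)=\Theta_*(\cdot+p)$. The fuel component satisfies
$$\big(\partial_t+c\partial_z-\ell^{-1}\partial_z^2+f(\theta)\big)V_2=-Y_p\big(f(\theta)-f(\theta_p)\big)-\dot p\,Y_p'.$$
Since $e^{\kappa z}Y_p$ is bounded, the right-hand side is $O(de^{-\sigma t})$ uniformly in $z$. There are $z_0$ and $f_0>0$ such that $f(\theta)\ge f_0$ for $z\ge z_0$. For $z\le z_0$, the function $V_2$ is already bounded by (19). We may therefore replace $f(\theta)$ on the left by $\max(f(\theta),f_0)$, at the cost of another error $O(de^{-\sigma t})$. Taking $\sigma<f_0$, the maximum principle gives $\|V_2\|_\infty\le Cde^{-\sigma t}$.

It follows that $(\partial_t+c\partial_z-\partial_z^2)V_1=O(de^{-\sigma t})$ in $C_0$. Duhamel's formula gives $\|V_1\|_\infty\le Cd$, which closes the argument for small $d$. It also gives $\|V_1\|_\infty\to0$, because the heat semigroup tends to zero strongly on $C_0$. Finally, $p(t)$ converges exponentially by (19).

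*Assertion (ii).* We use the following result of [10]. If a map of a Banach space has the form $x\mapsto Tx+O(\|x\|^2)$, with $T$ bounded and of spectral radius greater than $1$, then every $C^1$ curve of fixed points through $0$ is unstable. The time-one map of (1) is smooth near $\Theta_*$ in $\Theta_*+X$. The unstable eigenfunction belongs to $X$, and the translates of $\Theta_*$ form a $C^1$ curve of fixed points. The assertion follows.

*Assertion (iii).* The nonlinearity is not smooth on $X_\kappa$, and $\mathcal L_0$ has no spectral gap on $X$. We therefore work with time-periodic functions; compare [5, 19]. Choose $0<\kappa'<\min(\kappa,\operatorname{Re}\nu_1(i\tau_*))$. Let $L^2_w$ and $H^2_w$ carry the weight $e^{-\kappa z}$ for $z\le0$ and $e^{\kappa'z}$ for $z\ge0$. Let $S(z)$ be a smooth step from $0$ to $1$, and put
$$\mathcal Y=L^2(\mathbb T;L^2_w),\qquad\mathcal X=\big(H^1(\mathbb T;L^2_w)\cap L^2(\mathbb T;H^2_w)\big)\oplus\mathbb R\,(S,0),$$
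where $\mathbb T=\mathbb R/2\pi\mathbb Z$. We seek solutions $\Theta_*+V(z,\tau t)$ with $V\in\mathcal X$, in a frame moving at speed $c+\tilde c$. The resulting equation defines a smooth map of $(V,\tilde c,\tau,\ell)$ into $\mathcal Y$. This is because $\mathcal X\subset L^\infty$ and the reaction term contains the factor $Y$, which decays at $+\infty$.

At the bifurcation point, the linearisation acts on the $n$th Fourier mode as $in\tau_*-\mathcal L_0$.

For $n\ne0$, no spatial exponent at $+\infty$ has real part in $[-\kappa',\kappa]$. The operator therefore has the same index, kernel and Jordan chains as on $X_\kappa$. It is invertible for $|n|\ge2$, with sectorial bounds as $|n|\to\infty$, and it has a simple kernel for $n=\pm1$.

For $n=0$, exactly one exponent lies in that range, namely the exponent $0$ of the mode $(1,0)$. The summand $\mathbb R(S,0)$ restores index zero. The kernel is spanned by $\Theta_*'$, which is not in the range because the eigenvalue $0$ is simple. Adding the unknown $\tilde c$ and a phase condition in $z$ makes this block an isomorphism.

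Lyapunov–Schmidt reduction, equivariant under time shifts, now leaves a single complex equation
$$\zeta\,H(|\zeta|^2,\tau,\ell)=0$$
for the amplitude $\zeta$ of the first mode. Here $H$ is smooth, and $H(0,\tau,\ell)$ is a nonvanishing multiple of $i\tau-\lambda(\ell)$, where $\lambda(\ell)$ is the critical eigenvalue. Since $\operatorname{Re}\lambda'(\ell_*)>0$, the implicit function theorem solves $H=0$ for $(\tau,\ell)$ as smooth functions of $|\zeta|^2$. For $\zeta\ne0$ the first Fourier mode is nonzero, so these solutions are pulsating flames. ∎

## 6 Summary and outlook

At high activation energy, the ZFK flame is stable and selected in one dimension when $\ell<\ell_*$ and unstable when $\ell>\ell_*$. The transition is a Hopf bifurcation. The proof covers three time scales: the slow scale $\epsilon^{-1}$, the flame scale $1$, and the chemical scale $\epsilon^2$. The first two are described by the single relation (17). The third requires Proposition 3.3, which involves no small parameter. Since (8) concerns only the reactive-diffusive zone, we expect that proposition to be useful for other flames with the same inner structure, such as flame balls.

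Several questions remain. The selection result is local, and we give no lower bound for the basin of attraction that is uniform in $\epsilon$. We have not determined the direction of the Hopf bifurcation, and Theorem 4.2 is a spectral statement only. Finally, it is natural to ask whether the flame is one-dimensionally stable for $\ell\le1$ at every activation energy.
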